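\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.85cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Alg}{\mathfrak A}
\newcommand{\Hd}{\mathcal H}
\newcommand{\Repart}{\operatorname{Re}}
\newcommand{\inter}{\operatorname{int}}

\title[Pseudoconcave topological manifolds]{Rigidity and flexibility of
pseudoconcave topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
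We determine in which dimensions a topological submanifold of a complex
surface with pseudoconvex complement has the analytic structure known
for smooth submanifolds. In real dimension two it is always a complex
curve. This removes the graph hypothesis from Hartogs' theorem of 1909.
More generally, a point-separating algebra with the local maximum modulus
property on a topological surface consists of holomorphic functions for
a unique complex structure. For hypersurfaces the answer is negative:
$\CP^2$ contains a topological $3$-sphere with Stein complement, and this
sphere is not foliated by complex curves. We construct compact topological
hypersurfaces with Stein complement in $\CP^n$ for every $n\ge2$,
although smooth ones do not exist for $n\ge3$.
\end{abstract}
\maketitle

\section{Introduction}

When does pseudoconvexity of the complement force a submanifold to carry
complex structure? Two classical theorems give answers. Hartogs proved
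that a continuous complex function is holomorphic if the complement of
its graph is pseudoconvex \cite{Hartogs}. By Levi's condition, a smooth
real hypersurface that is pseudoconvex from both sides is foliated by
complex hypersurfaces. Shcherbina proved the second statement for
continuous graphs in $\C^2$ \cite{Shcherbina}. Some hypothesis on the
set is needed, since Wermer constructed a set with pseudoconvex
complement that contains no analytic disk \cite{Wermer}.

We settle the question in complex surfaces when the set is only assumed
to be a topological manifold. Hartogs' theorem remains true in this
generality, and the theorem of Levi and Shcherbina becomes false.

Throughout, $Z$ is a complex manifold of dimension $n\ge2$. A closed set
$X\subset Z$ is \emph{pseudoconcave} if every point of $Z$ lies in a
coordinate ball $B$ for which $B\setminus X$ is pseudoconvex. A
\emph{topological submanifold} is a closed subset that is a manifold
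without boundary in the subspace topology. We do not require it to be
locally flat. A \emph{continuum} is a nonempty compact connected set.

\subsection*{Surfaces and the maximum principle}

\begin{theorem}[Topological Hartogs theorem]\label{thm:hartogs}
A topological submanifold of real dimension two in a complex surface is
pseudoconcave if and only if it is a complex analytic curve.
\end{theorem}

The cusp $z^2=w^3$ shows that the curve may be singular. The theorem
follows from an intrinsic statement. An algebra $A$ of continuous complex
functions on a space $X$ has the \emph{local maximum modulus property} if
\begin{equation}\label{eq:max}
 \max_K|f|=\max_{\partial K}|f|
\end{equation}
for every $f\in A$ and every nonempty compact $K\subset X$. Here
$\partial K$ is the boundary in $X$. All algebras are complex and contain
the constants.

\begin{theorem}[Maximum modulus algebras]\label{thm:algebra}
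Let $X$ be a topological surface and let $A$ be an algebra of continuous
functions on $X$ that separates points and has the local maximum modulus
property. Then $X$ has a unique structure of a Riemann surface for which
every function in $A$ is holomorphic.
\end{theorem}

Rudin proved this on the disk for algebras that contain an injective
function \cite{Rudin1953}. He later showed that separation of points is
not enough if \eqref{eq:max} is required only for the whole disk
\cite{Rudin1958}. In Theorem~\ref{thm:algebra} no single function is
assumed to be injective, or even to have totally disconnected fibers.

\begin{corollary}[Spectra and hulls]\label{cor:hull}
Let $X$ be an open subset of the maximal ideal space of a uniform algebra,
disjoint from the Shilov boundary. If $X$ is a topological surface, then
it is a Riemann surface on which all Gelfand transforms are holomorphic.
In particular, if $K\subset\C^N$ is compact with polynomial hull
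$\widehat K$, and $\widehat K\setminus K$ is a topological surface, then
$\widehat K\setminus K$ is an analytic curve in $\C^N\setminus K$.
\end{corollary}

\smallskip
\noindent\emph{Sketch of the proof.}
Lemma~\ref{lem:morse} adapts, and Proposition~\ref{prop:points} resembles,
part of the proof of the pluriharmonic Kneser theorem by
Kalaj and Zhong \cite{KalajZhong}. They control the homology of half-space
sections by the Morse index bound on a Stein manifold, duality, and a map
of degree one. They then recover a single fiber from the family of all
sections through it.

Here the index bound is applied to the complement of $X$, and duality
converts it into \eqref{eq:max}. It follows that a finite union of fibers
of generic functions cannot enclose a region of $X$. Unlike in
\cite{KalajZhong}, no proper map is given. We find one by showing that
too many large fibers would cross in a closed quadrilateral. After
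localization this map $f$ has degree one, so the zero set of every small
perturbation $f+g$ is connected. Since these zero sets enclose no region,
their intersections are connected too. The zero sets through two points
of one fiber intersect in exactly those points. Hence $f$ is injective,
and Rudin's theorem applies.

Related results include Hirschowitz's theorem for sets of locally finite
$(2n-2)$-dimensional measure \cite{Hirschowitz}, the theorems on continuous
graphs in higher dimensions \cite{Chirka,PawlaschykShcherbina}, and
Valnegri's recent theorem on pseudoconcave subsets of such graphs
\cite{Valnegri}. Each assumes a measure bound or a projection that is
injective on the set.

\subsection*{Hypersurfaces in projective space}

A smooth compact real hypersurface in $\CP^n$ is Levi-flat precisely when
its complement is Stein. For $n\ge3$ there are no such hypersurfaces.
This is due to Lins Neto in the real-analytic case \cite{LinsNeto} and to
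Siu in the smooth case \cite{Siu}. Cao and Shaw treated Lipschitz
Levi-flat hypersurfaces \cite{CaoShaw}. The case $n=2$ is the well-known
Levi-flat problem. For topological hypersurfaces we obtain existence in
every dimension.

\begin{theorem}[Hypersurfaces with Stein complement]\label{thm:projective}
For every $n\ge2$, there is a compact connected topological submanifold
$X\subset\CP^n$ of real dimension $2n-1$ such that $\CP^n\setminus X$ is
Stein. For $n=2$ one can take $X$ homeomorphic to $S^3$. This sphere has
no topological foliation by complex curves.
\end{theorem}

This is a case of a general existence theorem.

\begin{theorem}\label{thm:flexible}
Let $Z$ be a compact complex manifold of dimension $n\ge2$. Let $M$ be a
smooth closed real hypersurface that divides $Z$ into two handlebodies
with handles of index at most $n$. Then $Z$ contains a pseudoconcave set
homeomorphic to $M$.
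\end{theorem}

Every compact $Z$ contains such an $M$, namely the level $n+\frac12$ of a
self-indexing Morse function.

\smallskip
\noindent\emph{Sketch of the proof.}
We now read the index bound and duality as a recipe. Both sides of $X$
must be built from cells of dimension at most $n$. Suppose that two
strongly pseudoconvex domains are separated by a product $M\times[-1,1]$.
Since $\dim M=2n-1$, a fine $(n-1)$-skeleton of $M$ has a dual skeleton of
the same dimension. We enlarge the lower domain along the cylinder over
one skeleton and the upper domain along the cylinder over the other.
The remaining region is again a product, and its fibers are short.
Eliashberg's handle theorem \cite{Eliashberg} restores pseudoconvexity
by a small diffeomorphism. The products obtained by iteration decrease
to a copy of $M$. For $n=2$, the $2$-handles have a framing obstruction.
We remove it by adding genus and use Bing's shrinking theorem
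\cite{Bing} to keep the limit a manifold.

The closest earlier constructions are those of Gompf
\cite{Gompf2005,Gompf2022}, who used Casson handles to obtain topological
$3$-manifolds that bound a Stein domain on one side. The addition of genus
appears in \cite{Forstneric2003}, and its relation to Bing doubling in
\cite{FreedmanQuinn}. The iteration resembles the constructions of
$UV^k$ maps of Bestvina--Walsh and Ferry \cite{Ferry}. The passage to the
limit through relations is in the spirit of \cite{AncelCannon}.

We make no claim about smooth or foliated hypersurfaces in $\CP^2$.
We also leave open the analogue of Theorem~\ref{thm:hartogs} in real
codimension two for $n\ge3$.

\section{Half-space sections of a pseudoconcave set}\label{sec:sections}

Homology and cohomology have coefficients in $\Z/2\Z$, and $H^j_c$ denotes
compactly supported \v Cech cohomology.

\begin{lemma}\label{lem:morse}
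Let $B\subset\C^n$ be a ball and let $X\subset B$ be relatively closed,
with $B\setminus X$ pseudoconvex. For a polynomial $f$ and $c\in\R$, put
$E=X\cap\{\Repart f\ge c\}$. Then $H^j_c(E)=0$ for $j\le n-2$.
\end{lemma}

\begin{proof}
For an open set $G\subset B$, write $G_c=G\cap\{\Repart f<c\}$.
If $G$ is Stein, then
\begin{equation}\label{eq:runge}
 H_i(G,G_c)=0,\qquad i>n .
\end{equation}
This is the theorem of Andreotti and Narasimhan on Runge pairs
\cite{AndreottiNarasimhan}. As in \cite[Lemma~2.1]{KalajZhong}, it follows
by adding to $\Repart f$ a small multiple of a strictly plurisubharmonic
exhaustion of $G$. After a generic perturbation, the sum has only
critical points of index at most $n$.

Put $\Omega=B\setminus X$, so that $B\setminus E=\Omega\cup B_c$.
The sequence of a triple and excision give an exact sequence
\[
 H_i(B,B_c)\longrightarrow H_i(B,B\setminus E)
 \longrightarrow H_{i-1}(\Omega,\Omega_c).
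\]
By \eqref{eq:runge}, the outer groups vanish for $i\ge n+2$. By Alexander
duality, the middle group is $H^{2n-i}_c(E)$.
\end{proof}

In degree zero we recover the known maximum principle for pseudoconcave
sets \cite{Slodkowski}.

\begin{corollary}\label{cor:max}
In the setting of Lemma~\ref{lem:morse}, the polynomials have the local
maximum modulus property on $X$.
\end{corollary}

\begin{proof}
Suppose that \eqref{eq:max} fails for $f$ and $K$, and put $c=\max_K|f|$.
Multiply $f$ by a constant of modulus one so that it takes the value $c$
on $K$. Then $E\cap K$ is nonempty, compact, and disjoint from
$\partial K$. It is therefore open in $E$, so $H^0_c(E)\ne0$.
This contradicts Lemma~\ref{lem:morse}, since $n\ge2$.
\end{proof}

In particular, there are no pseudoconcave topological submanifolds of
dimension zero or one. An isolated point has empty boundary, and a
polynomial can vanish at both ends of an arc without vanishing on the arc.
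Thus Theorems~\ref{thm:hartogs} and~\ref{thm:projective} cover all
positive codimensions that occur in a complex surface.

\section{Acyclic sections and point fibers}\label{sec:fibers}

Let $X$ and $A$ be as in Theorem~\ref{thm:algebra}. Fix a chart of $X$
that contains the closure of the unit disk $D\subset\R^2$. Let $\Alg$ be
the uniform closure of $A$ on $\overline D$. Then \eqref{eq:max} holds for
$f\in\Alg$ and nonempty compact $K\subset\overline D$, with the boundary
taken in $\R^2$.

\subsection{Sections}

Call $f\in\Alg$ \emph{thin} if it is nonconstant on every nonempty open
subset of $D$. Equivalently, its fibers are nowhere dense. For $x\ne y$,
the functions with $f(x)=f(y)$ form a proper closed subspace of $\Alg$.
By Baire's theorem, there is a thin function that is injective on any
prescribed countable subset of $\overline D$. A \emph{section} is a
compact subset of $\overline D$ contained in a finite union of fibers of
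thin functions.

\begin{lemma}\label{lem:acyclic}
A section does not separate $\R^2$. The intersection of any nonempty family
of connected sections is connected or empty.
\end{lemma}

\begin{proof}
A section $K$ lies in the zero set of a finite product
$g=\prod(f_i-c_i)$ with all $f_i$ thin. This zero set is nowhere dense.
A bounded component of $\R^2\setminus K$ would lie in $D$ and have its
boundary in $K$. By \eqref{eq:max}, $g$ would vanish on it, which is
impossible. Hence $\check H^1(K)=0$ by Alexander duality.

The union of two sections is a section. The Mayer--Vietoris sequence
therefore shows that two connected sections have connected or empty
intersection. The assertion for finite families follows by induction.
The general case follows because a directed intersection of continua is
a continuum.
\end{proof}

For $p\in D$, let $C_f(p)$ be the component of
$\{x\in\overline D:f(x)=f(p)\}$ that contains $p$. Call $p$
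\emph{exceptional} if $C_f(p)$ meets $\partial D$ for every thin $f$.
The next argument is a variant of Moore's theorem on triods
\cite{Moore1928}.

\begin{lemma}\label{lem:discrete}
The exceptional points have no accumulation point in $D$.
\end{lemma}

\begin{proof}
Suppose that distinct exceptional points $p_k$ converge to $p\in D$.
We choose thin functions $f_1,f_2,f_3$ and points
$a_1,a_2,a_3\in\partial D$ successively. Take $f_i$ injective on the set
of all $p_k$, with $f_i(a_j)\ne f_i(p)$ for $j<i$. Put
$C_{i,k}=C_{f_i}(p_k)$ and choose a point in $C_{i,k}\cap\partial D$.
After passing to a subsequence, these points converge to a point $a_i$.
Since $f_i(a_i)=f_i(p)$, the points $a_1,a_2,a_3$ are distinct.

Choose disjoint open arcs $I_i\subset\partial D$ about the $a_i$. After
discarding finitely many indices, each continuum
$Y_k=C_{1,k}\cup C_{2,k}\cup C_{3,k}$ meets all three arcs. Any two of
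these continua intersect. Indeed, choose a point of $Y_k$ in each $I_i$.
These points cut $\partial D$ into three arcs, none of which meets all
of $I_1,I_2,I_3$. Disjoint continua in $\overline D$ cannot contain
interlacing pairs of boundary points. A continuum disjoint from $Y_k$
thus meets at most one of the three arcs so obtained, and cannot be $Y_l$.

For $k<l$, choose $(i,j)$ with $C_{i,k}\cap C_{j,l}\ne\emptyset$.
By Ramsey's theorem we may pass to a subsequence on which $(i,j)$ is
constant. Then
\[
 C_{i,1}\qquad\text{and}\qquad C_{j,3}\cup C_{i,2}\cup C_{j,4}
\]
are connected sections. The injectivity of $f_i$ and $f_j$ on the $p_k$
gives $C_{i,1}\cap C_{i,2}=C_{j,3}\cap C_{j,4}=\emptyset$. The intersection
of the two sections is therefore the disjoint union of the nonempty
compact sets $C_{i,1}\cap C_{j,3}$ and $C_{i,1}\cap C_{j,4}$.
This contradicts Lemma~\ref{lem:acyclic}.
\end{proof}

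\subsection{Proper maps}

We use three classical theorems. The first is Moore's decomposition
theorem \cite{Moore1925}, \cite[Section~25]{Daverman}. Given an upper
semicontinuous decomposition of a planar domain into continua that do not
separate the plane, the quotient is a surface and the quotient map is a
proper homotopy equivalence. The second is Sto\"ilow's theorem
\cite{Stoilow,Whyburn}. A continuous open map from a surface to $\C$ with
totally disconnected fibers is holomorphic for some complex structure on
the surface. The third is Rudin's theorem \cite{Rudin1953}. Suppose that
an algebra of continuous functions on a closed disk in $\C$ contains the
coordinate function, and that each of its members attains its maximum
modulus on the boundary circle. Then each member is holomorphic in the
open disk.

\begin{lemma}\label{lem:factor}
Let $f\in\Alg$, let $G\subset D$ be open, and let $\Delta\subset\C$ be an
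open disk disjoint from $f(\partial G)$. Let $U$ be a component of
$G\cap f^{-1}(\Delta)$. Then $f|_U=f^*\circ\pi$, where $U^*$ is a Riemann
surface, $\pi:U\to U^*$ is a proper surjection of degree $\pm1$ with
connected fibers, and $f^*:U^*\to\Delta$ is proper and holomorphic.
\end{lemma}

\begin{proof}
The map $f:U\to\Delta$ is proper. The components of its fibers form an
upper semicontinuous decomposition of $U$ into continua. Each such
continuum is also a component of a fiber of $f$ in $\overline D$.
It does not separate the plane, since by \eqref{eq:max} a region enclosed
by it would belong to the same component. Let $\pi:U\to U^*$ be the
quotient map. By Moore's theorem, $U^*$ is a surface and $\pi$ has degree
$\pm1$. The induced map $f^*$ is proper and has totally disconnected
fibers. By Sto\"ilow's theorem it remains to prove that $f^*$ is open.

A component of the compact set $U\cap f^{-1}(c)$ has arbitrarily small
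open neighborhoods $N\Subset U$ with $c\notin f(\partial N)$. Choose $r>0$
with $|f-c|\ge3r$ on $\partial N$. It suffices to show that
$f(\overline N)$ contains every $c'$ with $|c'-c|<r$. If not, let $b$ be a
point of $f(\overline N)$ nearest to $c'$, and put $a=(b+c')/2$. Then
$|b-c|<2r$, and $b$ is the unique point of $f(\overline N)$ nearest to
$a$. Take $0<s<|b-a|$. The compact set
$K=\{x\in\overline N:|f(x)-b|\le s\}$ lies in $N$, and $|f-b|=s$ on
$\partial K$. On $K$ the function $1/(f-a)$ is a uniform limit of
polynomials in $f$. Its modulus is maximal only where $f=b$, contrary to
\eqref{eq:max}.
\end{proof}

\begin{proposition}[Fibers are points]\label{prop:points}
If $f$ is thin in Lemma~\ref{lem:factor}, then $\pi$ is a homeomorphism.
For the resulting complex structure on $U$, every function in $\Alg$ is
holomorphic.
\end{proposition}

\begin{proof}
First let $q\in U^*$ be a point at which $f^*$ is unramified. After an
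affine change of $f$, we may assume that $f^*(q)=0$ and that $f^*$ maps a
closed neighborhood of $q$ homeomorphically onto the closed unit disk.
Let $U_0$ be the preimage under $\pi$ of the interior of this neighborhood.
Then $f$ maps $U_0$ properly onto the open unit disk, with connected
fibers and degree $\pm1$. Also $|f|=1$ on $\partial U_0$.

We claim that for $g\in\Alg$ with $\|g\|<1/4$, the set
\[
 S_g=\{x\in U_0:f(x)+g(x)=0\}
\]
is a continuum. The set $V=U_0\cap\{|f|<1/2\}$ is connected. It thus lies
in one component $U_1$ of $U_0\cap\{|f+g|<3/4\}$. For $0\le t\le1$, the
zeros of $f+tg$ in $U_0$ lie in the compact subset
$U_0\cap\{|f|\le1/4\}$ of $V$. Hence the proper map $f+g$ from $U_1$ to the
disk of radius $3/4$ has degree $\pm1$. Apply Lemma~\ref{lem:factor} to
this map. Its holomorphic factor has degree one and is bijective, which
proves the claim.

Suppose that $\pi^{-1}(q)=S_0$ contains distinct points $x,y$. Let
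$\mathfrak I\subset\Alg$ be the ideal of functions vanishing at both.
Its common zero set is $\{x,y\}$, since $\Alg$ separates points. For an
open disk in $D$, consider the $g\in\mathfrak I$ for which $f+g$ is
constant on that disk. They form a closed affine subspace that does not
contain $0$, and hence is nowhere dense. By Baire's theorem, the set
\[
 \mathcal G=\{g\in\mathfrak I:\|g\|<1/4,\ f+g\text{ is thin}\}
\]
is dense in the ball of radius $1/4$ in $\mathfrak I$. It contains $0$.
Consequently
\[
 \bigcap_{g\in\mathcal G}S_g=\{x,y\}.
\]
Each set on the left is a connected section, which contradicts
Lemma~\ref{lem:acyclic}.

Thus $\pi$ is a homeomorphism over the complement of the discrete
ramification set of $f^*$. There $f$ is a local coordinate, and Rudin's
theorem shows that every $g\in\Alg$ is holomorphic. Now let $q$ be a
ramification point. The bounded holomorphic function $g\circ\pi^{-1}$ has
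a limit at $q$. The set $\pi^{-1}(q)$ is nowhere dense, so $g$ equals this
limit on all of $\pi^{-1}(q)$. Since $\Alg$ separates points,
$\pi^{-1}(q)$ is a single point. The singularity of $g$ there is removable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
Suppose that two complex structures on a connected open subset of $X$
make $A$ holomorphic. A function of $A$ that is nonconstant on this set is
a local coordinate for both outside a discrete subset. The identity map is
therefore holomorphic, and the structures agree. This proves uniqueness
and reduces existence to the disk $D$.

Let $p\in D$ be nonexceptional, and choose a thin $f$ with
$C_f(p)\subset D$. This component has an open neighborhood $G\Subset D$
with $f(p)\notin f(\partial G)$. Apply Proposition~\ref{prop:points} with
a small disk $\Delta$ about $f(p)$. It gives the required structure
near $p$.

Let $p$ be exceptional. By Lemma~\ref{lem:discrete}, a small punctured
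disk about $p$ is now a Riemann surface. It is conformally an annulus
$\{r<|\zeta|<R\}$, with $0\le r<R\le\infty$ and with the end $|\zeta|\to r$
corresponding to $p$. For $g\in A$, the function $g-g(p)$ tends to zero at
this end. If $r>0$, it vanishes identically by Schwarz reflection, which
contradicts separation of points. Thus $r=0$, and $\zeta$ extends to a
coordinate at $p$ in which every $g\in A$ is holomorphic.
\end{proof}

\section{Thin splittings}\label{sec:splittings}

Let $Z$ and $M$ be as in Theorem~\ref{thm:flexible}, each with a fixed
Riemannian metric, and put $I=[-1,1]$. In this section a \emph{domain} is
a compact smooth submanifold of $Z$ of codimension zero, possibly empty or
disconnected. It is strongly pseudoconvex if its boundary is. Corners are
rounded without mention.

\subsection{Handles}

A handle of index $k$ attached to a domain $W$ is an embedded product of
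disks $h=D^k\times D^{2n-k}\subset Z$ that meets $W$ exactly in
$\partial D^k\times D^{2n-k}\subset\partial W$. We use Eliashberg's theorem
in the following form
\cite{Eliashberg,CieliebakEliashberg,ForstnericSlapar}.

\begin{lemma}[Eliashberg]\label{lem:handle}
Let $h$ be a handle of index $k\le n$ attached to a strongly pseudoconvex
domain $W$, with $(k,n)\ne(2,2)$. For every neighborhood $U$ of $h$, there
is a diffeomorphism $\varphi$ of $Z$, supported in $U$, such that
$\varphi(W\cup h)$ is strongly pseudoconvex and contains $W$.
\end{lemma}

Indeed, a $C^0$-small isotopy preserving $W$ makes the core disk totally
real, with boundary tangent to the complex tangencies of $\partial W$.
Arbitrarily thin strongly pseudoconvex handles can be attached along such
a disk, and $h$ is isotopic to them in $U$.

For $k=n=2$, the \emph{belt torus} of $h$ is the solid torus
$D^2\times\partial D^2$, and its core is the \emph{belt circle}. A
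\emph{narrowing} of $h$ is a subset $h^0=D^2_r\times D^2$, where $D^2_r$ is
a smaller concentric disk. Both $h^0$ and $h$ are tubular neighborhoods
of the disk $\{0\}\times D^2$ in $W\cup h$. Hence there is a diffeomorphism
$\psi$ of $Z$, supported in any given neighborhood of $h$, with
\begin{equation}\label{eq:narrow}
 \psi(W\cup h)=W\cup h,\qquad \psi(h^0)=h .
\end{equation}
A \emph{ramified Bing double} in a solid torus is obtained by taking
$g\ge0$ parallel copies of the core, replacing each by its Bing double,
and thickening the $2g$ circles to disjoint solid tori.

\begin{lemma}\label{lem:grope}
Let $n=2$, and let $h$ be a $2$-handle attached to a strongly pseudoconvex
domain $W$. Let $U$ be a neighborhood of $h$ and let $\delta>0$. There is a
diffeomorphism $\varphi$ of $Z$, supported in $U$, such that
\[
 \varphi(W\cup h)=W'\cup h_1\cup\dots\cup h_{2g}.
\]
Here $W'\supset W$ is strongly pseudoconvex, and the $h_i\subset U$ are
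disjoint $2$-handles of diameter less than $\delta$ attached to $W'$.
The preimages of their belt tori form a ramified Bing double in the belt
torus of $h$.
\end{lemma}

The proof is in Appendix~\ref{app:handles}. We also need Bing's shrinking
theorem \cite{Bing}; see \cite{FreedmanQuinn,DiscEmbedding} for the
ramified case.

\begin{lemma}[Bing]\label{lem:bing}
Let $T_0$ be a solid torus with a Riemannian metric. Let $T_{j+1}$ consist
of a ramified Bing double in each component of $T_j$, for all $j\ge0$.
For every $\delta>0$ there are $j$ and a diffeomorphism $\beta$ of $T_0$,
equal to the identity near $\partial T_0$, such that every component of
$\beta(T_j)$ has diameter less than $\delta$.
\end{lemma}

\subsection{Shortening the fibers}

\begin{definition}\label{def:splitting}
A \emph{splitting} is a triple $(W,\Hd,P)$ of the following kind.
The domain $W$ is strongly pseudoconvex, and $\Hd$ is a finite family of
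disjoint $2$-handles attached to $W$, empty if $n\ge3$. Writing
$W^+=W\cup\bigcup_{h\in\Hd}h$, the map
\[
 P:M\times I\longrightarrow Z\setminus\inter W^+
\]
is a diffeomorphism. The belt torus of $h\in\Hd$ is
$P(T_h\times\{1\})$ or $P(T_h\times\{-1\})$, and the solid tori
$T_h\subset M$ are required to be pairwise disjoint.
\end{definition}

Put $B_h=h\cup P(T_h\times I)$. These compact sets are pairwise disjoint.
The \emph{graph} of the splitting is the compact set
\begin{equation}\label{eq:graph}
 \Gamma=\{(P(m,t),m):m\in M,\ t\in I\}\cup\bigcup_{h\in\Hd}B_h\times T_h
 \ \subset Z\times M .
\end{equation}
Its projections are $Z\setminus\inter W$ and $M$. The \emph{width} of a
compact subset of $Z\times M$ is the supremum of the diameters of its
intersections with the sets $\{z\}\times M$ and $Z\times\{m\}$.

\begin{proposition}\label{prop:thin}
Let $(W,\Hd,P)$ be a splitting, let $O$ be a neighborhood of its graph,
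and let $\varepsilon>0$. There is a splitting $(W',\Hd',P')$ with
$W\subset\inter W'$ whose graph lies in $O$ and has width less than
$\varepsilon$.
\end{proposition}

\begin{proof}
Fix $\delta>0$. We construct a splitting whose graph has width at most
$C\delta$ and lies within distance $C\delta$ of $\Gamma$. The constants
$C$ depend only on $n$, so this suffices.

\smallskip
\noindent\emph{Step 1. Small handles and small tori.}
This step is needed only for $n=2$. Choose disjoint small neighborhoods
$U_h$ of the handles, with $U_h\cap B_{h'}=\emptyset$ for $h'\ne h$. Apply
Lemma~\ref{lem:grope} to each $h\in\Hd$, then to each new handle, and so
on, always with support in $U_h$. Pulling back the belt tori gives a
sequence of ramified Bing doubles in each $T_h$. Stop at a stage $j\ge1$
for which Lemma~\ref{lem:bing} applies to all $T_h$. Let $\varphi$ be the
composite of the diffeomorphisms used up to that stage. Let $\beta$ be the
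resulting diffeomorphism of $M$, supported in $\bigcup T_h$.

The map $\varphi\circ P\circ(\beta^{-1}\times\mathrm{id})$ belongs to a
splitting whose handles and tori have diameter less than $\delta$, and
whose domain contains $W$. A point of its graph that is not in $\Gamma$
lies in $(U_h\cup B_h)\times T_h$, or has the form $(z,m)$ with $z\in U_h$
and $P(m,t)\in U_h$ for some $t$. In the second case $m$ is close to $T_h$
when $U_h$ is a small neighborhood of $h$. The new graph thus lies within
distance $\delta$ of $\Gamma$ if the $U_h$ were chosen small enough.
We rename this splitting $(W,\Hd,P)$.

\smallskip
\noindent\emph{Step 2. A product with short fibers.}
Take a fine smooth triangulation of $M$ and a small $\eta>0$. Let $K_-$ be
the $(n-1)$-skeleton, and let $K_+$ be the $(n-1)$-skeleton of the dual
cell decomposition. Each top simplex of the barycentric subdivision is
the join of a face in $K_-$ and a face in $K_+$. Hence $K_\pm$ have
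disjoint smooth regular neighborhoods $N_\pm$ such that the region between
them is a product $\Sigma\times[0,1]$, with
$\Sigma\times\{0\}=\partial N_-$. Extend this product slightly to
$\Sigma\times[-1,2]$. The diameters of the segments
$\{\sigma\}\times[-1,2]$ can be made to tend to zero with the mesh.
For $n=2$, general position lets us take $N_\pm$ disjoint from the cores
of the tori $T_h$. Put
\[
 L=W^+\cup P\bigl(N_-\times[-1,1-\eta]\bigr)
        \cup P\bigl(N_+\times[-1+\eta,1]\bigr).
\]

The two added pieces are thickenings of cylinders over $K_-$ and $K_+$.
Subdivide these $n$-dimensional cylinders into product cells of height at
most $\eta$. Then $L$ is obtained from $W^+$ by attaching one handle of
index $k\le n$ for each $k$-cell outside $\partial W^+$. Handles of equal
index are disjoint. By uniform continuity of $P$, we can choose the mesh
and $\eta$ so that each of these handles, and its projection to $M$, has
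diameter less than $\delta$.

The complement of $\inter L$ is again a product. Over the complement of
$\Sigma\times(-1,2)$, it consists of vertical segments of length $\eta$ in
the coordinates $P$. The remaining part is the product of $\Sigma$ with
the planar strip
\[
 \bigl([-1,0]\times[1-\eta,1]\bigr)\cup\bigl([0,1]\times[-1,1]\bigr)
 \cup\bigl([1,2]\times[-1,-1+\eta]\bigr).
\]
Fiber this strip by arcs that are vertical in its two arms and horizontal
in its middle, and that turn within boxes of height $2\eta$. Index the arcs
by $[-1,2]$, using the first coordinate near the two ends. This gives a
diffeomorphism $P_1:M\times I\to Z\setminus\inter L$. For small mesh and
small $\eta$ it satisfies
\begin{equation}\label{eq:short}
 \operatorname{diam}P_1(\{m\}\times I)<\delta,\qquad
 P_1(m,t)=P(m',t')\ \Longrightarrow\ \operatorname{dist}(m,m')<\delta .
\end{equation}

\smallskip
\noindent\emph{Step 3. Pseudoconvexity.}
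Suppose first that $n\ge3$. Apply Lemma~\ref{lem:handle} to all the
$0$-handles of $L$, in disjoint small neighborhoods. Then apply it to the
images of the $1$-handles, and continue up to index $n$. Let $\Phi$ be the
composite. Then $W'=\Phi(L)$ is strongly pseudoconvex and contains $W$.

Suppose that $n=2$. Choose narrowings $h^0$ of the handles $h\in\Hd$ that
miss the two added pieces. The diffeomorphism \eqref{eq:narrow} takes $L$
to a domain obtained from $W$ by attaching handles. These are the images
of the $h^0$ and of the handles of Step~2. Apply Lemma~\ref{lem:handle} to
the $0$-handles and then to the $1$-handles. The composite $\Phi_0$ of
these three diffeomorphisms takes $L$ to the union of a strongly
pseudoconvex domain $W'\supset W$ and a family $\Hd'$ of disjoint
$2$-handles. Project their belt tori to $M$ in the coordinates
$\Phi_0\circ P_1$. By Steps~1 and~2 and \eqref{eq:short}, the projections
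have diameter less than $3\delta$. Since $\dim M=3$, an arbitrarily small
perturbation of $P_1$ makes the projected belt circles disjoint. The
projected belt tori of suitable narrowings are then disjoint too. Let
$\Phi$ be $\Phi_0$ followed by the diffeomorphism \eqref{eq:narrow} for
these narrowings.

In both cases $(W',\Hd',P')$ is a splitting, where $P'=\Phi\circ P_1$.
The map $\Phi$ has at most $n+2$ factors. Each is supported in disjoint
small neighborhoods of the current images of handles that originally had
diameter less than $\delta$. If the preceding factors move points by at
most $d$, the next one therefore moves points by at most $\delta+2d$.
Thus $\Phi$ moves points by at most $3^{n+2}\delta$.

By \eqref{eq:short}, the fibers of $P'$ have diameter at most $C\delta$,
and the points $(P'(m,t),m)$ lie within distance $C\delta$ of $\Gamma$.
The handles in $\Hd'$ and their tori also have diameter at most $C\delta$.
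The same then holds for the sets $B_h\times T_h$ in \eqref{eq:graph}, and
each of these contains a point $(P'(m,t),m)$. This proves both estimates.
Finally, move all the data by a diffeomorphism that is $C^2$-close to the
identity and pushes $\partial W'$ outward. It preserves strong
pseudoconvexity and gives $W\subset\inter W'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flexible}]
Remove an open collar of $M$ from $Z$. Apply Lemma~\ref{lem:handle} to the
handles of the two remaining handlebodies in order of index. For $n=2$,
leave the $2$-handles in $\Hd$, and make their tori disjoint by general
position and \eqref{eq:narrow}, as in Step~3. This gives a splitting.

A compact set of width less than $\varepsilon$ has a compact neighborhood
of width less than $\varepsilon$. By Proposition~\ref{prop:thin}, we can
therefore choose splittings $(W_j,\Hd_j,P_j)$ with graphs $\Gamma_j$, and
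compact neighborhoods $Q_j$ of $\Gamma_j$, such that
\[
 W_j\subset\inter W_{j+1},\qquad Q_{j+1}\subset Q_j ,
\]
and such that $Q_j$ has width less than $1/j$ and lies within distance
$1/j$ of $\Gamma_j$. The compact set $Q=\bigcap Q_j$ has width zero, so
both of its projections are injective. Their images are $M$ and
\[
 X=\bigcap_j\,(Z\setminus\inter W_j).
\]
Hence $X$ is homeomorphic to $M$. For a coordinate ball $B$, the open sets
$B\cap\inter W_j$ are pseudoconvex and increase to $B\setminus X$.
By the Behnke--Stein theorem, $B\setminus X$ is pseudoconvex.
\end{proof}

\section{Consequences}\label{sec:consequences}

\begin{proof}[Proof of Theorem~\ref{thm:hartogs}]
A complex curve in a complex surface is locally the zero set of one
holomorphic function, so it is pseudoconcave. Conversely, let $B$ be a
coordinate ball with $B\setminus X$ pseudoconvex. By
Corollary~\ref{cor:max} and Theorem~\ref{thm:algebra}, $X\cap B$ is a
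Riemann surface on which the coordinates are holomorphic. Its inclusion in
$B$ is proper, so its image is an analytic curve by Remmert's proper
mapping theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hull}]
The Gelfand transforms separate points. They satisfy \eqref{eq:max} on
compact sets disjoint from the Shilov boundary, by Rossi's theorem
\cite{Rossi}. Thus Theorem~\ref{thm:algebra} applies. The uniform closure
of the polynomials on $K$ has maximal ideal space $\widehat K$, and its
Shilov boundary lies in $K$. Remmert's theorem gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:projective}]
Put $a=\lfloor n/2\rfloor$ and $b=n-1-a$. Write the homogeneous coordinates
as $(z',z'')\in\C^{a+1}\times\C^{b+1}$. The connected hypersurface
$M=\{|z'|=|z''|\}$ divides $\CP^n$ into disk bundles over $\CP^a$ and
$\CP^b$. These are handlebodies with indices at most $2a\le n$ and
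$2b\le n$. Theorem~\ref{thm:flexible} gives a pseudoconcave set $X$
homeomorphic to $M$. Every locally pseudoconvex proper open subset of
$\CP^n$ is Stein \cite{Takeuchi}, so $\CP^n\setminus X$ is Stein.

For $n=2$ we have $M=S^3$. Every topological foliation of $S^3$ by surfaces
has a compact leaf, by Solodov's extension of Novikov's theorem
\cite{Solodov}. A compact complex curve has nonzero class in
$H_2(\CP^2;\Z)$, whereas $H_2(X;\Z)=0$. Hence $X$ has no foliation by
complex curves.
\end{proof}

\appendix

\section{Two-handles in complex surfaces}\label{app:handles}

Here $n=2$, and $J$ is the complex structure. A curve in the boundary of a
strongly pseudoconvex domain is Legendrian if it is tangent to the complex
tangencies. The following is Eliashberg's thickening construction
\cite{Eliashberg,CieliebakEliashberg}. We recall it to show that the core
need not be a disk.

\begin{lemma}\label{lem:tube}
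Let $W$ be strongly pseudoconvex. Let $S\subset Z\setminus\inter W$ be a
compact totally real surface that meets $\partial W$ transversally and
exactly along a Legendrian circle $\Lambda=\partial S$. After arbitrarily
small perturbations of $S$ and $W$ near $\Lambda$, the union of $W$ with a
suitable, arbitrarily thin, tubular neighborhood of $S$ is strongly
pseudoconvex.
\end{lemma}

\begin{proof}
Perturb the data so that $S$ is real analytic near $\Lambda$ and
$J(TS)\subset T\partial W$ along $\Lambda$. Complexifying a collar of
$\Lambda$ in $S$ gives holomorphic coordinates $z_j=x_j+iy_j$, with
$x_2\in\R/\Z$, in which
\[
 S=\{y=0,\ x_1\ge0\},\qquad W=\{x_1+q(x_2,y)\le0\},\qquad q=O(|y|^2).
\]
Strong pseudoconvexity gives $q_{y_2y_2}>0$ along $\Lambda$. Replacing
$z_1$ by $(e^{\lambda z_1}-1)/\lambda$ adds $\lambda y_1^2/2$ to the
quadratic part of $q$. For large $\lambda$ we thus have $q\ge2a|y|^2$ near
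$\Lambda$, with $a>0$. For small $\tau>0$, intersect $W$ near $\Lambda$
with $\{x_1+a|y|^2+\tau\le0\}$, and round the corner by a regularized
maximum. This preserves strong pseudoconvexity and changes $W$ only where
$|y|^2=O(\tau)$. For small $y\ne0$ the boundary now has the form
$|y|=r(x_1)$, with $r'<0$ and $r''<0$.

A hypersurface of this form is strongly pseudoconvex if $rr''<1$. Indeed,
the Levi form of $|y|^2-r(x_1)^2$ is
\[
 \tfrac12\bigl((1-rr'')|v_1|^2+|v_2|^2-(r')^2|v_1|^2\bigr).
\]
A complex tangent vector satisfies $(rr'+iy_1)v_1+iy_2v_2=0$, and hence
$|v_2|\ge|r'||v_1|$.

Starting at a very small radius $r_0$, continue $r$ by the solution of
$rr''=1/2$ with the same slope. Along it, $(r')^2=\log(r/r_1)$ for some
$0<r_1<r_0$. The slope reaches zero at radius $r_1$, after an interval of
length
\[
 \int_{r_1}^{r_0}\frac{dr}{\sqrt{\log(r/r_1)}}=O(r_0).
\]
Continue by the constant $r_1$ and smooth the two junctions, keeping
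$rr''<1$. Along the rest of $S$ use the tube of radius $r_1$ for a
Hermitian metric that is Euclidean in these coordinates. This tube is
strongly pseudoconvex for small $r_1$, since the squared distance to a
totally real surface is strictly plurisubharmonic near the surface.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:grope}]
All isotopies below are ambient and supported in $U$. First push
$\partial W$ slightly outward near the attaching circle. The later small
changes near that circle will then not cut into the original domain.
Make the attaching circle Legendrian by a $C^0$-small isotopy.

Let $S$ be a compact connected oriented surface attached transversally
along a Legendrian circle. It is totally real near its boundary. The
algebraic numbers of its positive and negative complex points are
\[
 I_\pm(S)=\tfrac12\bigl(\chi(S)+e(S)\pm c(S)\bigr).
\]
Here $e(S)$ is the normal Euler number relative to the contact framing,
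and $c(S)$ is the Chern number of $TZ|_S$ relative to the trivialization
given by $TS$ along $\partial S$. If $I_+=I_-=0$, a $C^0$-small isotopy
fixed near the boundary makes $S$ totally real. This is the cancellation
theorem of Eliashberg and Kharlamov; see \cite{Forstneric1992}.

A Legendrian stabilization of the boundary is a $C^0$-small isotopy. It
raises $e$ by one and changes $c$ by one, with either sign
\cite{Eliashberg,Gompf1998}. It thus raises either one of $I_\pm$ by one.
Stabilize until the core disk of $h$ has $I_+=I_-=g\ge0$. Let $S$ be
obtained from this disk by adding $g$ unknotted tubes near its center.
This lowers $\chi$ by $2g$ and preserves $e$ and $c$, so $I_\pm(S)=0$.

The standard description of a capped surface
\cite{FreedmanQuinn,DiscEmbedding} gives
\[
 h=N\cup h_1\cup\dots\cup h_{2g}.
\]
Here $N$ is a tubular neighborhood of $S$, and the $h_i$ are disjoint
$2$-handles attached to $N$, the thickened caps of the tubes. Their belt
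tori form a ramified Bing double in the belt torus of $h$. For $g=1$, the
attaching circle of $h$ and the two belt circles are the Borromean rings.

Fix $\delta'>0$. Contract the central part of $h$ and its normal disks by
an isotopy preserving $W$. We may then assume that the $h_i$ lie in a ball
of diameter $\delta'$ and that the fibers of $N$ have diameter less than
$\delta'$. Make $S$ totally real by an isotopy that moves points by less
than $\delta'$. Finally, shrink $N$ along its fibers and apply
Lemma~\ref{lem:tube}. This takes $W\cup N$ to a strongly pseudoconvex
domain $W'$ by a diffeomorphism that moves points by $O(\delta')$.
For small $\delta'$, the images of the $h_i$ have diameter less than
$\delta$. The composite of all these diffeomorphisms is $\varphi$.
\end{proof}

\end{document}
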